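\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\rH}{\mathrm H}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Quartic hypersurfaces]{The essential $\CH_0$-dimension of quartic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $\CH_0$-group of a very general hypersurface of degree at least $4$ and sufficiently large dimension, in characteristic different from $2$, is not universally supported on any proper closed subset. In degree at least $7$, dimension $7$ is large enough. We also show that in characteristic $0$ a very general quartic of dimension at least $12$ is not stably birational to any variety of smaller dimension.
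\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over a field $k$. Following Voisin \cite{VoiCubic}, its \emph{essential $\CH_0$-dimension} is the least dimension of a closed subset $W\subset X$ such that $\CH_0(W_L)\to\CH_0(X_L)$ is onto for all fields $L\supset k$. If $k$ is algebraically closed, it is $0$ exactly when $X$ has an integral decomposition of the diagonal. At the other extreme, if it is $n$, then $X$ is not stably birational to a variety of smaller dimension.

For very general hypersurfaces, the specialization method \cite{Voi,CTP,Tot,Sch} shows that this invariant is positive in a wide range. Hotchkiss \cite{Hot} reached all degrees $\ge5$ in all dimensions. B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} then reached quartics. Both results hold in characteristic different from $2$.

Much less is known about the exact value in the Fano range. For a very general complex cubic it is $0$ or $n$ \cite{VoiCubic}, so it is $3$ for cubic threefolds by \cite{EGFS}. Mboro \cite{Mbo} obtained the value $3$ for very general quartic threefolds. See \cite{FL} for applications, and \cite{CL} for related results on generic hypersurfaces over nonclosed fields.

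We strengthen the theorem of \cite{BBPZ} by showing that the invariant takes its largest possible value.

\begin{theo}\label{thm:main}
Let $k$ be an uncountable algebraically closed field with $\mathrm{char}(k)\ne2$, and let $X\subset\bP^{n+1}_k$ be a very general hypersurface of degree $d$. Assume that
\[
 d\ge4\ \text{ and }\ n\ge n_0:=3\cdot10^{10},\qquad\text{or}\qquad d\ge7\ \text{ and }\ n\ge7.
\]
Then, for every closed subset $W\subsetneq X$, no odd multiple of $\Delta_X$ is rationally equivalent to a cycle supported on $(W\times X)\cup(X\times W)$. In particular, $X$ has essential $\CH_0$-dimension $n$, and it is not stably birational to a variety of smaller dimension.
\end{theo}

In characteristic $0$ and for $d\ge n+2$, the essential $\CH_0$-dimension is $n$ because $X$ has a nonzero regular $n$-form. So in characteristic $0$ the theorem determines the invariant for all but finitely many pairs $(n,d)$ with $d\ge4$.

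The constant $n_0$ comes from a combinatorial construction which has not been optimized. We do not prove the conclusion of Theorem~\ref{thm:main} for $4\le d\le6$ and $n<n_0$, and we prove nothing about cubics. A separate argument gives the birational consequence for quartics of much smaller dimension.

\begin{theo}\label{thm:small}
Let $k$ be an uncountable algebraically closed field of characteristic $0$, and let $X$ be a very general quartic of dimension $n$, where $n=9$ or $n\ge12$. If $Z\times\bP^s\dashrightarrow X$ is a dominant rational map whose generic fiber has a point of odd degree, then $\dim Z\ge n$. In particular, $X$ is not ruled, and it is not stably birational to a variety of smaller dimension.
\end{theo}

For comparison, the non-ruledness theorems of Koll\'ar \cite{Kol} and Fiammengo \cite{Fia} require $d\ge2\lceil(n+2)/3\rceil$, so they reach quartics only for $n\le4$.

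\subsection*{Overview of the proof}

We degenerate $X$ to a quadric bundle $Y$ over a product $S$ of very general elliptic curves. The property in Theorem~\ref{thm:main} depends only on the function field, so no control of the rest of the special fiber is needed (Section~\ref{sect:gen}).

The obstruction is constructed in Section~\ref{sect:quadric}. A self-correspondence of $Y$ has two multiplicities, one over each factor, which we measure by the action on the cohomology of $S$. We prove that they have the same parity if the coefficients of the quadric are monomials forming a Sidon set. The model for this statement is Karpenko's theorem \cite{Kar} on a single quadric of first Witt index $1$. That theorem does not apply here, since our correspondences need not preserve the fibers of $Y\to S$. We cut them down to curves and compare both multiplicities with the canonical class, in the spirit of Rost's degree formula \cite{Mer}. The comparison is a reciprocity law in the Witt ring of a curve over a valued field. The use of Tate curves to detect classes on $S$ goes back to Gabber \cite[Appendix]{CT}; see also \cite{BO}.

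In Section~\ref{sect:quart} we realize such a bundle as a limit of quartics. Two ideas are taken from \cite{BBPZ}: the weighted rescaling of the normal directions of a nonlinear subvariety, and the use of products of two $2\times2$ minors to produce the coefficients. For Theorem~\ref{thm:small} we use a base of positive geometric genus, together with the theorem of Karpenko and Merkurjev \cite{KM}.

\section{Generalities}\label{sect:gen}

Throughout, $k$ is uncountable and algebraically closed, with $\mathrm{char}(k)\ne2$. We call a hypersurface \emph{very general} if it has an equation whose coefficients are algebraically independent over the prime field.

Call an $n$-dimensional variety $X$ \emph{essential} if, for every dense open $U\subset X$, no odd multiple of $\Delta_U$ vanishes in $\CH_n(U\times U)$. This is a birational property. By the localization sequence it is the first conclusion of Theorem~\ref{thm:main}. It implies that no odd multiple of the generic point $\delta\in\CH_0(X_{k(X)})$ comes from a proper closed subset of $X$. Hence an essential smooth projective variety has essential $\CH_0$-dimension $n$.

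Call $X$ \emph{stably compressible} if there is a dominant map $\varphi\colon Z\times\bP^s\dashrightarrow X$, with $\dim Z<n$, whose generic fiber has a point of odd degree. Here the fiber is taken in the domain of definition. A variety which is stably birational to one of smaller dimension, for example a ruled variety, is stably compressible.

\begin{lemm}\label{lemm:curve}
Let $X$ be projective and stably compressible. Then there are an extension $L/k(X)$ of odd degree and a morphism $\bP^1_L\to X$ sending $0$ to $\delta$ and $\infty$ into a proper closed subset of $X$. In particular, $X$ is not essential.
\end{lemm}

\begin{proof}
Choose $L$ and $(z,u)\in(Z\times\bP^s)(L)$ with $\varphi(z,u)=\delta$. For general $u_0\in\bP^s(k)$ the map $\varphi$ is defined at $(z,u_0)$. The image of this point lies in the closure of $\varphi(Z\times u_0)$, which has dimension less than $n$. Now restrict $\varphi$ to the line from $(z,u)$ to $(z,u_0)$. The last assertion follows by pushing forward from $L$ to $k(X)$.
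\end{proof}

We say that hypersurfaces of degree $d$ \emph{degenerate to} a $k$-variety $Y$ if there is a smooth quasi-projective $k[[\tau]]$-scheme $\cX$ with the following properties. Its generic fiber is a dense open subset of a very general hypersurface of degree $d$, and its special fiber is integral and birational to $Y$.

We will use the following result \cite[Theorem 3.1]{KM}, in the case of first Witt index $1$.

\begin{theo}[Karpenko--Merkurjev]\label{thm:KM}
Let $Q$ be an anisotropic projective quadric over a field $K$ of characteristic different from $2$, whose form has Witt index $1$ over $K(Q)$. Let $W$ be a complete $K$-variety whose closed points all have even degree. If $W_{K(Q)}$ has a point of odd degree, then $\dim W\ge\dim Q$.
\end{theo}

\begin{prop}\label{prop:spec}
Assume that hypersurfaces of degree $d$ degenerate to $Y$. Let $X$ be a very general hypersurface of degree $d$ and dimension $\dim Y$ over $k$.
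\begin{enumerate}
\item If $Y$ is essential, then so is $X$.
\item Let $\mathrm{char}(k)=0$. Suppose that $Y$ is fibered over a non-uniruled variety $S$, and that the generic fiber is a quadric $Q$ over $K=k(S)$ as in Theorem~\ref{thm:KM}. Then $X$ is not stably compressible.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $X$ is not essential, or that it is stably compressible. This is already so over a countable algebraically closed subfield of $k$. That subfield embeds in $\overline{k(\!(\tau)\!)}$ so that the coefficients of $X$ go to those of the hypersurface underlying $\cX$. After a finite base change, the generic fiber of $\cX$ therefore has the same property.

(1) Let $e\Delta_U=0$ with $e$ odd and $U$ dense and open in the generic fiber. Remove from $\cX$ the closure of the complement of $U$. This leaves a dense open subset $V$ of the special fiber. Specialization \cite[\S20.3]{Ful} gives $e\Delta_V=0$, a contradiction.

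(2) We specialize the curve of Lemma~\ref{lemm:curve}, as in \cite{KolSp}. Let $\overline\cX$ be a projective closure of $\cX$. Since the degree of $L$ is odd, the valuation defined by the special fiber extends to $L$ with a residue field $\ell$ of odd degree over $K(Q)$. Let $\mathcal O$ be its valuation ring. By Springer's theorem and Theorem~\ref{thm:KM}, every $K$-morphism $\Spec\ell\to Q$ has the generic point as its image.

Resolve $\bP^1_{\mathcal O}\dashrightarrow\overline\cX$ by blowing up closed points. The reductions of the sections $0$ and $\infty$ are joined by a chain of copies of $\bP^1_\ell$ meeting in $\ell$-points. The reduction of $0$ maps to the generic point of $Y$.

Suppose that an $\ell$-point of a member of the chain maps to the generic point of $Y$, compatibly with $K\subset\ell$. Then this member maps rationally to $Y$. Its map to $S$ is constant, as $S$ is not uniruled. It thus defines a $K$-morphism $\bP^1_\ell\to Q$, and so all of its $\ell$-points map to the generic point of $Y$. By induction, the reduction of $\infty$ maps to the generic point of $Y$. Then $\infty$ maps to the generic point of $\cX$, a contradiction.
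\end{proof}

\section{An essential quadric fibration}\label{sect:quadric}

\subsection{Construction}

Let $\gamma_1,\ldots,\gamma_m\in k$ be algebraically independent over the prime field. Let $E_i$ be the elliptic curve with affine equation
\[
 y_i^2=x_i+x_i^{-1}+\gamma_i,
\]
and put $S=E_1\times\cdots\times E_m$. The divisor of $x_i$ is even. So $x_i$ defines a class in $\rH^1(E_i,\bZ/2)$, that is, a line bundle with a nondegenerate quadratic form.

A subset $A\subset\{0,1\}^m$ is a \emph{Sidon set} if no four distinct elements of $A$ have sum zero modulo $2$. Fix such a set, with $r=|A|-2\ge1$. The form
\[
 q=\mathop{\perp}_{a\in A}\langle x^a\rangle,\qquad x^a=x_1^{a_1}\cdots x_m^{a_m},
\]
extends to a nondegenerate form on a sum of line bundles on $S$. Let $Y\to S$ be the bundle of isotropic lines. It is smooth and projective, of dimension $m+r$. Let $h$ be the first Chern class of the dual of the tautological line bundle.

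\begin{prop}\label{prop:quadric}
The variety $Y$ is essential.
\end{prop}

The proof takes up the rest of this section.

\subsection{The degree of a correspondence}

We trivialize all Tate twists. Lift the class of $x_i$ to $\chi_i\in\rH^1(E_i,\bZ_2)$, and put
\[
 \omega=\chi_1\cdots\chi_m\in T:=\bigotimes_i\rH^1(E_i,\bZ_2)\subset\rH^m(S,\bZ_2).
\]
An $m$-cycle $P$ on $S\times S$ acts on $\rH^m(S,\bZ_2)$ by $\beta\mapsto\mathrm{pr}_{1*}(P\cdot\mathrm{pr}_2^*\beta)$. It therefore induces an endomorphism of the K\"unneth summand $T$. Since $P$ is defined over a finitely generated field, this endomorphism commutes with an open subgroup of the Galois monodromy group of the $E_i$. That group contains an open subgroup of $\mathrm{SL}_2(\bZ_2)^m$ by \cite{Igu}. So the endomorphism is a scalar $\lambda(P)\in\bZ_2$.

The cup product is nondegenerate on $T$, the other K\"unneth summands are orthogonal to $T$, and the transpose $P^t$ acts by the adjoint. Hence
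\begin{equation}\label{eq:sym}
 \lambda(P^t)=\lambda(P),\qquad\lambda(\Delta_S)=1.
\end{equation}
Every other K\"unneth summand of $\rH^m$ has a factor $\rH^2(E_i)$, so it vanishes at the generic point of $S$. For a subvariety $P$ and $j\ge1$ we obtain
\begin{equation}\label{eq:cores}
 \lambda(P)\,\omega=\mathrm{cores}_{k(P)/k(S)}(\mathrm{pr}_2^*\omega)\quad\text{in }\rH^m(k(S),\bZ/2^j),
\end{equation}
where the right side is read as zero if $P$ does not dominate the first factor.

We evaluate \eqref{eq:cores} over a valued field. Choose a valuation $v$ on $k$ which is trivial on the prime field, has value group $\bQ$, and satisfies $v(\gamma_i)=-1$. Extend it to $k(x_1,\ldots,x_m)$ by choosing real numbers $v(x_i)\in(0,1)$ which are linearly independent in $\mathbb R/\bQ$. In the completion, $x_i+x_i^{-1}+\gamma_i$ is a square, so the completion contains $k(S)$. In its algebraic closure take the fixed field of a Sylow pro-$2$ subgroup of the Galois group, and complete again. Call the resulting perfect field $K$.

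Every finite extension $K'/K$ has algebraically closed residue field and absolute Galois group $\bZ_2^m$. The $\bZ_{(2)}$-module $\Lambda(K')=v(K'^\times)/\bQ$ is free of rank $m$. Kummer theory gives
\[
 \rH^m(K',\bZ/2^j)=\textstyle\bigwedge^m\Lambda(K')/2^j\simeq\bZ/2^j,
\]
and in this top degree corestriction to $K$ is an isomorphism. The $v(x_i)$ form a basis of $\Lambda(K)$, so $\omega$ generates $\rH^m(K,\bZ/2^j)$. By \eqref{eq:sym} and \eqref{eq:cores},
\begin{equation}\label{eq:nondom}
 \lambda(P)=0\quad\text{if $P$ fails to dominate one of the two factors.}
\end{equation}

Let $P\in Y(K')$, and let $z_i\in K'^\times$ represent $\chi_i(P)$ modulo $4$. The form $\perp_{a\in A}\langle z^a\rangle$ is isotropic, so $v(z^{a-b})\in2\Lambda(K')$ for some $a\ne b$ in $A$. We may therefore write
\[
 \omega(P)=v(z_1)\wedge\cdots\wedge v(z_m)=2\mu(P)\in\bZ/4,\qquad\mu(P)\in\bZ/2.
\]
For an $m$-cycle on $Y\times Y$, let $\lambda$ denote the value on its image in $S\times S$. Restricting \eqref{eq:cores} to $K$, we see that $\lambda$ takes even values on $\CH_m(Y\times Y)$.

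\subsection{A reciprocity law}

The next lemma is the only place where the Sidon condition is used.

\begin{lemm}\label{lemm:rec}
Let $C$ be a smooth connected projective curve over $K$, with a $k$-morphism to $Y$. If a divisor $\sum n_PP$ has class $K_C+h$ modulo $2\,\mathrm{Pic}(C)$, then $\sum n_P\,\mu(P)=0$.
\end{lemm}

\begin{proof}
Put $F=K(C)$. Represent $\chi_i$ modulo $4$ by $z_i\in F^\times$. The divisor of $z_i$ is divisible by $4$. The map to $Y$ gives elements $U_a\in F$, not all zero, with
\begin{equation}\label{eq:iso}
 \sum_{a\in A}z^aU_a^2=0.
\end{equation}
Discard the $a$ with $U_a=0$. The divisor with multiplicities $H_P=\frac12\min_a\ord_P(z^aU_a^2)$ has class $-h$. So we must show that
\begin{equation}\label{eq:goal}
 \sum_P(\ord_P\eta+H_P)\,\mu(P)=0
\end{equation}
for every nonzero rational differential $\eta$ on $C$.

By \eqref{eq:iso}, the Pfister form $\Pf{z_1,\ldots,z_m}$ is hyperbolic. By \cite{EL}, this means that
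\[
 \{z_1,\ldots,z_m\}=2\psi\quad\text{for some }\psi\in K^M_m(F).
\]
Write $\psi$ as a sum of symbols, and let $\Psi\in W(F)$ be the sum of the corresponding Pfister forms. Let $\cF\subset F^\times$ be the finite set consisting of the entries of these symbols, the $z_i$ and the $U_a$. We will compare $\Psi$ with explicit local lifts of $\psi$.

\smallskip\noindent\emph{Step 1: local lifts.}
By a \emph{branch} we mean a valuation $w$ on $F$ of one of two kinds:
\begin{itemize}
\item for a closed point $P\in C$, the composite $w_P$ of $\ord_P$ with the valuation of $K(P)$;
\item for a point $y$ of type $2$ of the Berkovich curve $C^{\mathrm{an}}$ and a closed point $p$ of its smooth proper residue curve, the composite $w_{y,p}$ of the valuation $v_y$ with $\ord_p$.
\end{itemize}
Let $\Lambda_w$ be the value group modulo $v(k^\times)=\bQ$, tensored with $\bZ_{(2)}$. It is free of rank $m+1$. There are homomorphisms
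\[
 K^M_m(F)\to\textstyle\bigwedge^m\Lambda_w,\qquad W(F)\to\bF_2[\Lambda_w/2],
\]
given by $\{f_1,\ldots,f_m\}\mapsto\bigwedge w(f_i)$ and $\langle f\rangle\mapsto[f]$. Here $[f]$ is the group element defined by $w(f)$. If $J$ is the augmentation ideal, then $J^i/J^{i+1}=\bigwedge^i(\Lambda_w/2)$. Moreover $J^{m+1}=\{0,N_w\}$, where $N_w$ is the sum of all group elements.

Let $B_w\subset A$ be the set of $a$ for which $w(z^aU_a^2)$ is minimal. By \eqref{eq:iso} it contains two distinct elements $a,b$. Extend $a-b$ to a basis $a-b,e_2,\ldots,e_m$ of $\bZ^m$. Let $\Psi_w\in\bF_2[\Lambda_w/2]$ be the image of
\begin{equation}\label{eq:lift}
 \langle U_a\rangle\otimes\Pf{U_b/U_a,\,z^{e_2},\ldots,z^{e_m}}.
\end{equation}
Since $[z^{a-b}]=1$, we have
\[
 \Psi_w=([U_a]+[U_b])\sum_{e\in\bF_2^m/(a-b)}[z^e].
\]
This is zero if the kernel of the map $\bF_2^m\to\Lambda_w/2$, $e\mapsto w(z^e)$, has dimension at least $2$. Otherwise $B_w=\{a,b\}$. So $\Psi_w$ does not depend on the choices.

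As $w(z^{a-b})=2w(U_b/U_a)$ and $\bigwedge^m\Lambda_w$ is torsion free, the image of $\psi$ is
\[
 \pm\,w(U_b/U_a)\wedge w(z^{e_2})\wedge\cdots\wedge w(z^{e_m}).
\]
Hence $\Psi_w$ and the image of $\Psi$ agree modulo $J^{m+1}$. Define $\varepsilon(w)\in\bF_2$ by
\begin{equation}\label{eq:eps}
 \Psi=\Psi_w+\varepsilon(w)N_w\quad\text{in }\bF_2[\Lambda_w/2].
\end{equation}
Note that $\varepsilon(w)=0$ unless the values of the elements of $\cF$ generate $\Lambda_w/2$.

\smallskip\noindent\emph{Step 2: for each point $y$ of type $2$, we have $\sum_p\varepsilon(w_{y,p})=0$.}
We first find a single form $\Phi$ over $F$ with image $\Psi_w$ at every branch $w=w_{y,p}$. Let $B_y$ be the set of $a$ for which $v_y(z^aU_a^2)$ is minimal. It contains $B_w$ for all these branches.

If $B_y=\{a,b\}$, take the form \eqref{eq:lift}.

If $B_y=\{a,b,c\}$, extend $a-b,a-c$ by $e_3,\ldots,e_m$ to a basis modulo $2$, and take
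\[
 \Phi=\bigl(\langle U_a\rangle\Pf{z^{b-c}}\perp\langle U_b\rangle\Pf{z^{a-c}}\perp\langle U_c\rangle\Pf{z^{a-b}}\bigr)\otimes\Pf{z^{e_3},\ldots,z^{e_m}}.
\]
By symmetry we may assume $a,b\in B_w$. Then the third term has image zero and $[z^{b-c}]=[z^{a-c}]$, so $\Phi$ has image $\Psi_w$.

If $|B_y|\ge4$, take $\Phi=0$. Indeed, four elements of a Sidon set are affinely independent modulo $2$. So the map $\bF_2^m\to v_y(F^\times)/2$ has a kernel of dimension at least $3$. The kernel of $\Lambda_w/2\to v_y(F^\times)/2$ has order $2$. Thus $\bF_2^m\to\Lambda_w/2$ has a kernel of dimension at least $2$, and $\Psi_w=0$.

Now write $\Psi-\Phi=\langle g_1,\ldots,g_t\rangle$. Its image at $w_{y,p}$ is $\varepsilon(w_{y,p})N_w$. We read off $\varepsilon(w_{y,p})$ as the coefficient of the nonzero element of the kernel of $\Lambda_w/2\to v_y(F^\times)/2$. Only the $g_i$ with $v_y(g_i)\in2v_y(F^\times)$ can contribute. Rescale these by squares so that they become units at $y$, and let $\bar g$ be the residue of their product. Then $\varepsilon(w_{y,p})=\ord_p(\bar g)$ modulo $2$. The claim follows, since a principal divisor has degree zero.

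\smallskip\noindent\emph{Step 3: we have $\sum_P\varepsilon(w_P)=0$.}
By semistable reduction \cite{BPR}, over a finite Galois extension of $K$ the curve has a Galois-stable skeleton of the following kind. It is a finite graph whose leaves at infinity are the zeros and poles of the elements of $\cF$, and whose other vertices have type $2$. Its open edges are the skeleta of open annuli or punctured discs. The remaining directions at the vertices lead into open discs, on which every element of $\cF$ has constant absolute value. Subdivide so that the Galois group reverses no edge, and so that the set of dominant terms of \eqref{eq:iso} is constant along each open edge. Let $\Sigma\subset C^{\mathrm{an}}$ be the quotient graph.

Consider an annulus or punctured disc over an edge of $\Sigma$, and let $K'$ be the fixed field of its stabilizer. It has a coordinate $t$ defined over $K'$. Indeed, the stabilizer is a $2$-group acting trivially on the residue field, so it acts on the leading term of a coordinate through a character. By Kummer theory we can remove this character by rescaling, and then average the coordinate over the stabilizer.

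Each $f\in\cF$ has the form $ct^j(1+u)$ there, with $c\in K'^\times$ and $|u|<1$. For both branches $w$ at the ends of the edge, we obtain $\Lambda_w=\Lambda(K')\oplus\bZ_{(2)}$ with $w(f)=(v(c),j)$. The two sets $B_w$ also agree. So $\varepsilon$ takes the same value at the two ends of each edge.

If $P$ is not a leaf, or if $y$ is a vertex and $p$ is not the direction of an edge, then the values of $\cF$ at the corresponding branch lie in the saturation of $\Lambda(K)$. This has rank $m$, so $\varepsilon$ vanishes there. Summing $\varepsilon$ over both ends of all edges and applying Step 2 gives the claim.

\smallskip\noindent\emph{Step 4: residues.}
For a closed point $P$ with uniformizer $t$, write $\eta=u\,dt/t$. Let $\partial_P\in W(K(P))$ be the first residue of $\langle u\rangle\Psi$, that is, the reduction of its unit part. The residue theorem for Witt groups \cite{GHKS} states that
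\begin{equation}\label{eq:GHKS}
 \sum_P\mathrm{Tr}_{K(P)/K}(\partial_P)=0\quad\text{in }W(K).
\end{equation}
By Springer's theorem on henselian fields, $W(K(P))=\bF_2[\Lambda(K(P))/2]$, and $\partial_P$ depends only on the image of $\Psi$ at $w_P$. Let $N_P$ be the nonzero element of $I^m(K(P))$. Its transfer is the nonzero element of $I^m(K)$, because transfer corresponds to corestriction.

Apply \eqref{eq:eps} at $w=w_P$. The term $\varepsilon(w_P)N_w$ contributes $\varepsilon(w_P)N_P$ to $\partial_P$. For $a,b\in B_w$, the divisibility of $\ord_P(z_i)$ by $4$ gives
\[
 \ord_PU_a\equiv\ord_PU_b\equiv H_P\pmod2.
\]
So the Pfister form in \eqref{eq:lift} is unramified at $P$. Since $w(z^{a-b})=2w(U_b/U_a)$, its reduction is $\mu(P)N_P$. Therefore
\[
 \partial_P=\bigl((\ord_P\eta+H_P)\mu(P)+\varepsilon(w_P)\bigr)N_P.
\]
Now \eqref{eq:goal} follows from \eqref{eq:GHKS} and Step 3.
\end{proof}

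\subsection{Comparing the two multiplicities}

Let $h_1,h_2$ be the two pullbacks of $h$ to $Y\times Y$.

\begin{lemm}\label{lemm:step}
For $Z\in\CH_{m+1}(Y\times Y)$ we have $\lambda(Z\cdot h_1)\equiv\lambda(Z\cdot h_2)\pmod4$.
\end{lemm}

\begin{proof}
We may assume that $Z$ is a subvariety, and we replace it by its normalization. Let $K_Z$ be a canonical Weil divisor. We claim that
\begin{equation}\label{eq:can}
 \lambda(K_Z)+\lambda(Z\cdot h_2)\equiv0\pmod4.
\end{equation}
By \eqref{eq:sym} the same then holds with $h_1$ in place of $h_2$, and the lemma follows.

If $Z$ does not dominate the first copy of $S$, both terms vanish by \eqref{eq:nondom}. Otherwise its generic fiber $C_0$ is a regular projective curve over $k(S)$. Let $C$ be the normalization of $(C_0\otimes K)_{\mathrm{red}}$. It is smooth, and it maps to $Y$ by the second projection.

In characteristic $0$, the pullback of $K_Z$ to $C$ is $K_C$. In characteristic $p$ the two classes differ by a multiple of $p-1$ \cite{JW}, so they agree modulo $2\,\mathrm{Pic}(C)$. If a divisor $D$ on $Z$ pulls back to $\sum n_PP$ on $C$, then \eqref{eq:cores} gives
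\[
 \lambda(D)/2\equiv\sum n_P\,\mu(P)\pmod2.
\]
The multiplicities caused by inseparability are powers of $p$, so they do not affect this formula. Now \eqref{eq:can} is Lemma~\ref{lemm:rec} for the components of $C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quadric}]
Let $\Gamma\in\CH_{m+r}(Y\times Y)$. Apply Lemma~\ref{lemm:step} to $\Gamma\cdot h_1^{r-1-i}h_2^i$ for $0\le i<r$. We obtain a homomorphism
\[
 \nu\colon\CH_{m+r}(Y\times Y)\to\bZ/2,\qquad\nu(\Gamma)=\tfrac12\lambda(\Gamma\cdot h_1^r)=\tfrac12\lambda(\Gamma\cdot h_2^r).
\]
A quadric has degree $2$, so $\nu(\Delta_Y)=1$.

The $r+2$ terms of the equation of $Y$ are sections of $2h$ with sum zero and with no common zero. They define a morphism $\pi\colon Y\to\bP^r$ with $\pi^*\mathcal O(1)=2h$. If $W\subsetneq Y$ is closed, a general fiber of $\pi|_W$ is empty or has dimension less than $m$. So if $\Gamma$ is supported on $W\times Y$, the class $2^r\,\Gamma\cdot h_1^r$ is represented by a cycle which does not dominate the first copy of $S$. By \eqref{eq:nondom}, $\nu(\Gamma)=0$. The second formula for $\nu$ gives the same for cycles supported on $Y\times W$. Hence no odd multiple of $\Delta_Y$ is a sum of such cycles.
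\end{proof}

\section{Quartic degeneration}\label{sect:quart}

\subsection{Strategy}

We embed an open subset of the base in $\bA^N$, where $N=n+1$, and let the quadric appear in the normal directions. The following lemma is a form of the weighted rescaling in \cite[\S4]{BBPZ}.

\begin{lemm}\label{lemm:weights}
Let $S^\circ\subset\bA^N$ be a locally closed subvariety of codimension $c\ge2$. Let $f_1,\ldots,f_c$ be polynomials which generate its ideal at its generic point, and let $\mu_0,\ldots,\mu_c$ be polynomials which do not vanish identically on $S^\circ$. Suppose that $\deg\mu_0\le d$, and that there are polynomials $G_1,\ldots,G_c$ of degree at most $d$ with
\begin{equation}\label{eq:tri}
 G_j\equiv\mu_jf_j^2\quad\text{modulo the ideal }(f_if_l:\ i<j,\ l\le j).
\end{equation}
Then hypersurfaces of degree $d$ degenerate to the quadric fibration over $S^\circ$ defined by $\langle\mu_0,\ldots,\mu_c\rangle$.
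\end{lemm}

\begin{proof}
Let $G$ be a polynomial of degree $d$ whose coefficients are algebraically independent over a field of definition of the data. Put $\rho_j=c+1-j$ and
\[
 F_\tau=\mu_0+\sum_j\tau^{-2\rho_j}G_j+\tau G.
\]
This defines a very general hypersurface over $k(\!(\tau)\!)$. Introduce variables $U_j$ and substitute $f_j=\tau^{\rho_j}U_j$ in \eqref{eq:tri}. As the weights decrease, $F_\tau$ becomes
\[
 \widetilde F=\mu_0+\sum_j\mu_jU_j^2+\tau G',
\]
where $G'$ has coefficients in $k[\tau]$. Consider the subscheme of $\bA^{N+c}_{k[[\tau]]}$ given by $\widetilde F=0$ and $f_j=\tau^{\rho_j}U_j$. Its generic fiber is $\{F_\tau=0\}$. Its special fiber has a component birational to the given quadric fibration. At the generic point of this component the $c+1$ equations have independent differentials. A small neighborhood of that point is the required $\cX$.
\end{proof}

\subsection{Lifting coefficients}\label{sect:join}

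For quartics we use an ordered list of relations $f=w-\xi\xi'$, where $\xi,\xi'$ are variables and $w$ has degree at most $1$. To \emph{join} $\xi$ and $\xi'$ means to introduce a new variable $w$ and to append this relation to the list.

If $f'=w'-\xi\zeta$ is an earlier relation, then
\[
 \zeta f-\xi'f'=\zeta w-\xi'w'
\]
is quadratic. So is $f$ itself, and accordingly we regard the constant $1$ as joined to every variable. Multiplying two such quadratic polynomials gives a quartic satisfying \eqref{eq:tri}. We obtain the following rule.

\begin{quote}
$(*)$ \ If $\xi$ has already been joined to $\zeta$ and $\zeta'$, then a relation $w-\xi\xi'$ can be given the coefficient $\mu=\zeta\zeta'$.
\end{quote}

We may also introduce a new variable $s$ with the relation $f=s$. It can be given any quadratic coefficient.

\subsection{A Sidon set of coefficients}

\begin{prop}\label{prop:sidon}
Let $d\ge4$ and $n\ge n_0$, or let $d\ge7$ and $n\ge7$. Then hypersurfaces of degree $d$ degenerate to an $n$-dimensional variety $Y$ as in Proposition~\ref{prop:quadric}.
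\end{prop}

\begin{proof}
First let $d\ge7$ and $N\ge8$. Write $N=2m$ or $N=2m+1$, with $m\ge4$. Apply Lemma~\ref{lemm:weights} to the plane cubic models of the $E_i$:
\[
 f_i=v_i^2-x_i(x_i^2+\gamma_ix_i+1),\qquad G_i=x_if_i^2,\qquad\mu_0=1.
\]
If $N$ is odd, add a variable $s$ with the term $x_1x_2x_3x_4s^2$. The exponents of $1,x_1,\ldots,x_m,x_1x_2x_3x_4$ form a Sidon set, as required.

Now let $d\ge4$ and $n\ge n_0$. The coefficients will be edges of a graph without short cycles, built from two pieces.

Let $\cB$ be the incidence graph of the projective plane over $\bF_{11}$. It is connected, has girth $6$, and has $266$ vertices and $1596$ edges.

Let $p=1087$, which is prime, and let $M\ge4p^2$. The $p$ integers $2pj+(j^2\bmod p)$, $0\le j<p$, have distinct pairwise sums modulo $M$; this is the construction of Erd\H{o}s and Tur\'an \cite{ET}. Take two copies of $\bZ/M$, and connect $i$ in the first to $i+g$ in the second for each of these integers $g$. This gives a $p$-regular graph of girth at least $6$. Link its components by bridges with distinct endpoints. The result is a connected graph $\cT$ with $l=2M$ vertices, girth at least $6$, and all degrees equal to $p$ or $p+1$.

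Number the vertices of $\cT$ as $t_1,\ldots,t_l$, so that each $t_j$ with $j\ge2$ is adjacent to some $t_{j'}$ with $j'<j$. Add a vertex $t_0$ adjacent to $t_1$, and put $1'=0$. Take copies $\cB_1,\ldots,\cB_l$ of $\cB$. Number the vertices of $\cB_j$ in the same way as $u_{j,1},\ldots,u_{j,266}$, with $u_{j,i}$ adjacent to an earlier $u_{j,i'}$ for $i\ge2$. Connect $u_{j,1}$ to $u_{j,0}:=t_{j-1}$. All added edges are bridges, so the resulting graph $\cG$ has girth at least $6$.

Label $t_0$ by the constant $1$, and label the other $m=267l$ vertices by the variables $x_1,\ldots,x_m$. We identify vertices with their labels, and an edge with the product of its ends. The exponents of the edges, together with $0$, form a Sidon set. Indeed, a nonempty set of edges whose product is a square has even degree at every vertex other than $t_0$, hence also at $t_0$, and so it contains a cycle.

Start with the $3m$ variables $x_i,\bar x_i,y_i$. For $j=1,\ldots,l$ in turn, perform the following steps, using $(*)$.
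\begin{enumerate}
\item If $j\ge2$, join $t_j$ to $t_{j-1}$, with an unused edge of $\cB_{j-1}$ as coefficient. If $j\ge3$, also join $t_j$ to $t_{(j-1)'}$, with an unused edge of $\cB_{(j-1)'}$.
\item Join $t_j$ to $u_{j,1}$, with coefficient $t_{j-1}t_{(j-1)'}$. For $j=1$ use the coefficient $1$.
\item For $i=1,\ldots,265$, join $t_j$ to $u_{j,i+1}$, with coefficient $u_{j,i}u_{j,i'}$.
\end{enumerate}
After step (3), $t_j$ is joined to all vertices of $\cB_j$, and $1332$ edges of $\cB_j$ are unused. By $(*)$, each of them can serve to join $t_j$ to one further variable. This justifies step (1), subject to the count below.

Next, for each $i=1,\ldots,m$, choose two unused edges of $\cT$. Join $\bar x_i$ to both ends of the first, and $y_i$ to both ends of the second, using edges of the corresponding $\cB_j$. By $(*)$, the relations
\[
 1-\bar x_ix_i,\qquad(x_i+\bar x_i+\gamma_i)-y_i^2
\]
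can then be given the two chosen edges as coefficients.

There are enough edges for all this. Outside step (3), we use an edge of $\cB_j$ once to join $t_j$ to $t_{j+1}$, and otherwise at most once for each edge of $\cT$ at $t_j$. This makes at most $p+2<1332$ uses. The graph $\cT$ has at least $pl/2$ edges, of which we use $l-1+2m<535l$. So more than $8l$ remain.

The relations cut out a smooth complete intersection isomorphic to a dense open subset of $S$. The number of variables is
\[
 3m+(2l-3)+266l+4m=4274M-3.
\]
Since $N>n_0$, we can write $N=4274M-3+e$ with $M\ge4p^2$ and $0\le e<4274$. Add $e$ variables $s$. Take their coefficients, and $\mu_0$, to be distinct unused edges of $\cT$. The coefficients are now $1$ and distinct edges of $\cG$, and Lemma~\ref{lemm:weights} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:sidon}, \ref{prop:quadric} and~\ref{prop:spec}(1), $X$ is essential. The remaining assertions follow from the discussion in Section~\ref{sect:gen} and Lemma~\ref{lemm:curve}.
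\end{proof}

\subsection{Quartics of smaller dimension}

In this subsection $\mathrm{char}(k)=0$. Proposition~\ref{prop:spec}(2) does not require a Sidon set, and a single chain of relations suffices.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Write $n=3m+e$, where either $m\ge4$ and $0\le e\le2$, or $(m,e)=(3,0)$. In $\bA^{4m+3}$ consider the relations
\[
 f_i=w_i-x_ix_{i+1},\qquad1\le i\le2m+1.
\]
Restrict them to the subspace $\bA^{3m+1}$ given by $m+2$ affine-linear equations with algebraically independent coefficients. Let $S$ be their zero locus in the open set where all $x_i\ne0$. Thus $S$ is a general complete intersection, of dimension $m$, of $m+2$ hypersurfaces in $\mathbb G_m^{2m+2}$ with Newton polytope
\[
 \Pi=\mathrm{conv}(0,\ \epsilon_i,\ \epsilon_i+\epsilon_{i+1}),
\]
where the $\epsilon_i$ are the standard basis vectors.

By \cite{Kho}, $S$ is smooth and irreducible, and its geometric genus is
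\[
 \sum_{j=1}^{m+2}(-1)^{m+2-j}\binom{m+2}{j}\,\#\{\text{interior lattice points of }j\Pi\}.
\]
The sum of the $m+1$ odd-indexed coordinates is at most $1$ on $\Pi$. So $j\Pi$ has no interior lattice point for $j\le m+1$. On the other hand $(m+1)\Pi$ contains the unit cube, so $(1,\ldots,1)$ is interior to $(m+2)\Pi$. Hence the genus is positive, and $S$ is not uniruled.

By the computation in Section~\ref{sect:join}, we can give $f_1$ the coefficient $1$, and $f_i$ the coefficient $x_{i-1}$ for $i\ge2$. Add $e$ variables $s$, with the first $e$ of the coefficients $x_1x_6,\ x_2x_4$. Let $\sigma$ be the diagonal form with all these coefficients. Choose $\theta\in k$ transcendental over the field generated by the coefficients of the linear equations. By Lemma~\ref{lemm:weights}, quartics of dimension $n$ degenerate to the fibration over $S$ whose generic fiber $Q$ is given by
\[
 q=\sigma\perp\langle x_1x_4+\theta\rangle.
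\]

We check the hypotheses on $Q$ in Theorem~\ref{thm:KM}. Specialize the linear equations to
\[
 w_{2j-1}=x_{2j+1}\ \ (1\le j<m),\qquad w_{2m-1}=x_1,\qquad x_{2m+1}=x_{2m+2}=1.
\]
These transversally cut out a torus with coordinates $t_1=x_1$ and $t_{j+1}=x_{2j}$ for $1\le j<m$. On it,
\begin{gather*}
 x_{2j-1}=t_1\cdots t_j\ \ (1\le j\le m),\qquad x_{2m}=(t_2\cdots t_m)^{-1},\\
 x_1x_4=t_1t_3,\qquad\text{and, for }m\ge4,\qquad x_1x_6=t_1t_4,\quad x_2x_4=t_2t_3.
\end{gather*}
So the coefficients of $\sigma\perp\langle x_1x_4\rangle$ become monomials which are distinct modulo squares. The specialized form is therefore anisotropic.

This specialization is realized by a place of $k$, which we may choose to send $\theta$ to $0$ or to $\infty$. Let $\kappa$ be its residue field. By smoothness the place extends to $K=k(S)$, with residue field $\kappa(t_1,\ldots,t_m)$. The choice $\theta\mapsto0$ shows that $q$ is anisotropic.

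For $\theta\mapsto\infty$, divide the last coefficient by the square $\theta$. Then $Q$ has smooth reduction given by $\sigma\perp\langle1\rangle$, which is isotropic. So $K(Q)$ has a valuation whose residue field is purely transcendental over $\kappa(t_1,\ldots,t_m)$. The reduction of $\sigma$ stays anisotropic over this residue field. Hence $\sigma$ is anisotropic over $K(Q)$. As $\sigma$ has codimension $1$ in $q$, the Witt index of $q$ over $K(Q)$ is $1$.

Proposition~\ref{prop:spec}(2) now shows that $X$ is not stably compressible.
\end{proof}

\end{document}
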